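\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\title[Affine spaces in positive characteristic]{Affine Spaces in Positive Characteristic Determined by their Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\name}[1]{\textsc{#1}}
\renewcommand{\AA}{{\mathbb A}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Fp}{{\mathbb F}_{p}}
\newcommand{\Ga}{{\mathbb G}_{a}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\cc}{{\mathfrak c}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
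\DeclareMathOperator{\SL}{SL}

\begin{document}

\begin{abstract}
We prove that, for $n\geq 3$ and every field $k$ of positive characteristic, the abstract group $\Aut(\AA^n_k)$ determines $k$ and $\AA^n_k$ among geometrically integral affine varieties, up to normalization if $k$ is finite. For uncountable algebraically closed $k$, the characterization of $\AA^n_k$ is due to Cantat, Regeta and Xie.
\end{abstract}

\maketitle

\subsection*{Introduction}
A smooth manifold can be recovered from the abstract group of its diffeomorphisms, by a theorem of \name{Filipkiewicz} \cite{Fil}. Since many affine varieties have no symmetries at all, an algebraic counterpart can only hold for special varieties. The first one to ask about is the affine space $\AA^n$.

In 2006, \name{D\'eserti} \cite{Des} showed that the automorphisms of the group $\Aut(\AA^2_\CC)$ are inner up to field automorphisms. \name{Kraft} \cite{Kra} proved in 2017 that, over an algebraically closed field of characteristic zero, the ind-group $\Aut(\AA^n)$ determines $\AA^n$ among connected affine varieties. For the abstract group, \name{Kraft-Regeta-van Santen} \cite{KRS} obtained such a result over $\CC$ under assumptions on the geometry and the dimension of the competing variety.

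The strongest result so far is due to \name{Cantat-Regeta-Xie} \cite[Theorem~A]{CRX}: over an uncountable algebraically closed field, a connected affine variety $X$ with $\Aut(X)\simeq\Aut(\AA^n)$ is isomorphic to $\AA^n$. They raise the problem of weakening the hypotheses on the field. Uncountability is what provides algebraic families of commuting automorphisms of $X$, to which their structure theory applies. This theory has been extended to solvable families by \name{Cantat-Kraft-Regeta-van Santen} \cite{CKRS}. Over a countable field, however, it is not clear that $\Aut(X)$ contains any family of positive dimension.

\par\smallskip
Theorem~\ref{thm1} settles the problem in positive characteristic for all $n\geq3$, and also for $n=2$ if the field is not algebraic over $\Fp$. The role of uncountability is taken over by the growth of a single finitely generated subgroup.

\subsection*{The main results}
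A variety is a reduced scheme $X$ of finite type over a field $K$, and $\Aut(X)$ is the group of its $K$-automorphisms. It acts on functions by $gf:=f\circ g^{-1}$. Throughout, $K$ is an arbitrary field, $k$ is a field of characteristic $p>0$, and we assume that
\begin{equation}\tag{$*$}
n\geq 3,\quad\text{or}\quad n=2 \text{ and $k$ is not algebraic over }\Fp .
\end{equation}

\begin{thm}\label{thm1}
Let $X$ be an affine $K$-variety such that $\Aut(X)\simeq\Aut(\AA^n_k)$ as abstract groups.
\begin{enumerate}
\item If $X$ is geometrically integral, then $K\simeq k$ and the normalization of $X$ is isomorphic to $\AA^n_K$. If moreover $k$ is infinite, then $X\simeq\AA^n_K$.
\item If $X$ is connected, $K$ algebraically closed and $k$ infinite, then $K\simeq k$ and $X\simeq \AA^n_K$.
\end{enumerate}
\end{thm}
\noindent
Nothing is assumed about $\dim X$. For $n\geq3$ the theorem covers the finite fields and $\overline{\Fp}$, and for $n\geq 2$ it covers fields like $\Fp(t)$, $\overline{\Fp(t)}$ and $\Fp(\!(t)\!)$.

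The proof relates a notion from group theory to a geometric one.

\begin{defn}
Let $\Gamma$ be a group with a finite symmetric generating set. A non-trivial normal elementary abelian $p$-subgroup $U\subset\Gamma$ is called \emph{expanding} if for every $u\in U\setminus\{1\}$ there is a $\lambda>1$ such that, for all large $\ell$, the conjugates of $u$ by the words of length $\leq\ell$ generate a group of rank $\geq\lambda^\ell$.
\end{defn}

\begin{defn}
Let $X$ be an integral affine $K$-variety. A subgroup $Z\subset\Aut(X)$ is called \emph{generically algebraic} if for every $f\in\OOO(X)$ the orbit $Zf$ spans a finite dimensional vector space over the field of invariants $K(X)^Z$.
\end{defn}

\begin{thm}\label{thm2}
Let $X$ be a geometrically integral affine $K$-variety, $\Gamma\subset\Aut(X)$ a finitely generated group and $U\subset\Gamma$ an expanding subgroup. Then $U$ contains an infinite normal subgroup of $\Gamma$ which is generically algebraic.
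\end{thm}

From such a subgroup we will construct an action of the additive group $\Ga$ (Proposition~\ref{additive.prop}), and from this action a system of coordinates (Proposition~\ref{coord.prop}).

\begin{rem}
We do not treat $n=1$, nor $n=2$ with $k$ algebraic over $\Fp$. In the latter case the theorem of \name{Jung} and \name{van der Kulk} shows that all finitely generated subgroups of $\Aut(\AA^2_k)$ are virtually free, so Theorem~\ref{thm2} does not apply.
\end{rem}

We will use the following lemma of \name{Artin} several times.

\begin{lem}\label{artin.lem}
Let a group $Z$ act on a field $L$. Then $f_1,\ldots,f_r\in L$ are linearly independent over $L^Z$ if and only if the matrix $(uf_i)_{u\in Z,\,i\leq r}$ has rank $r$.
\end{lem}
\begin{proof}
A relation over $L^Z$ is a relation between the columns. Conversely, take a shortest relation between the columns, with one coefficient equal to $1$. Applying $v\in Z$ and subtracting, we see that all its coefficients are invariant.
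\end{proof}

\begin{rem}\label{rank.rem}
Thus $Z$ is generically algebraic if and only if the matrix $(uvf)_{u,v\in Z}$ has finite rank for every $f\in\OOO(X)$. This rank is not affected by field extensions. Note also that the property passes from $Z$ to its subgroups, and to groups $Z'\supset Z$ in which $Z$ is normal of finite index, because then $K(X)^Z$ is finite over $K(X)^{Z'}$.
\end{rem}

\subsection*{Pinched affine spaces}
Over a finite field one cannot avoid the normalization in Theorem~\ref{thm1}.

\begin{prop}
If $k$ is finite, there is a geometrically integral affine $k$-variety $X$ which is not normal and satisfies $\Aut(X)\simeq\Aut(\AA^n_k)$.
\end{prop}
\begin{proof}
Let $I\subset k[x_1,\ldots,x_n]$ be the ideal of the finite set $\AA^n(k)$. The algebra $k+I$ has finite non-zero codimension in the polynomial ring. So it is finitely generated and not normal, and $\AA^n_k$ is the normalization of $X:=\Spec(k+I)$. Automorphisms of $X$ lift to $\AA^n_k$, and automorphisms of $\AA^n_k$ preserve $I$.
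\end{proof}

\subsection*{Degrees in finite groups}
In this section $K$ is algebraically closed and $X$ is an irreducible normal affine variety of dimension $d\geq1$. Choose a normal projective completion $\bar X$ and an effective ample Cartier divisor $H$ with support $\bar X\setminus X$. Put $\OOO_m:=H^0(\bar X,mH)\subset\OOO(X)$. After replacing $H$ by a multiple, it is very ample and $\OOO_m=(\OOO_1)^m$. A basis $1,f_1,\ldots,f_N$ of $\OOO_1$ then embeds $X$ into $\AA^N$, and $\OOO_m$ consists of the restrictions of the polynomials of degree $\leq m$. For $g\in\Aut(X)$ we set
$$
\deg g:=\min\{m\geq 1\mid g\OOO_1\subset\OOO_m\text{ and } g^{-1}\OOO_1\subset\OOO_m\}.
$$
We have $\deg gh\leq\deg g\cdot\deg h$, so a product of $s$ elements of degree $\leq D$ has degree $\leq D^s$. Inside a finite group the exponent can be made independent of $s$.

\begin{prop}\label{finite.prop}
For every $r$ there is a constant $C_r=C_r(\bar X,H)$ with the following property. If a subgroup $V\subset\Aut(X)$ of order $\leq r$ is generated by elements of degree $\leq D$, then $\deg g\leq C_rD^{d^2}$ for all $g\in V$.
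\end{prop}

The proof uses the \emph{Lorentzian polynomials} of \name{Br\"and\'en-Huh} \cite{BH}. These are certain homogeneous polynomials with non-negative real coefficients, and we only need three facts about them.
\begin{enumerate}
\item[(L1)] The Lorentzian polynomials of degree $d$ in given variables form a closed set \cite[Definition~2.1]{BH}.
\item[(L2)] If the $H_i$ are nef divisors on an irreducible projective variety of dimension $d$ over an algebraically closed field, then $(\sum t_iH_i)^d$ is Lorentzian \cite[Theorem~4.6]{BH}.
\item[(L3)] The support of a Lorentzian polynomial $Q\neq0$ is M-convex \cite[Theorem~2.25]{BH}. Consequently \cite[\S4.4]{Mur}, the increasing function
$$
\textstyle\rho(I):=\max\{\sum_{i\in I}\alpha_i\mid t^\alpha\text{ occurs in }Q\}
$$
is submodular: $\rho(I\cup J)+\rho(I\cap J)\leq\rho(I)+\rho(J)$.
\end{enumerate}
We write $Q(I)$ for the value of $Q$ at the indicator vector of a set $I$ of indices.

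\begin{lem}\label{lorentz.lem}
Let $V$ be a finite group and $S\ni 1$ a generating set. There is a constant $C$ such that $Q(V)\leq C\,Q(S^d)$ for all Lorentzian polynomials $Q$ of degree $d$ in the variables $(t_g)_{g\in V}$ which are invariant under the right translations of $V$.
\end{lem}
\begin{proof}
By (L1), the invariant Lorentzian polynomials with $Q(V)=1$ form a compact set. So it suffices to show that $Q(S^d)>0$ for each of them. Otherwise $\rho(S^0)\leq\cdots\leq\rho(S^d)<d$, and so $\rho(S^j)=\rho(S^{j+1})=:e<d$ for some $j$. By submodularity there is a largest set $J\supset S^j$ with $\rho(J)=e$, and it contains $S^{j+1}$. For $s\in S$ we have $J\cap Js\supset S^js$, hence $\rho(J\cap Js)\geq e$. Submodularity gives $\rho(J\cup Js)\leq e$, and therefore $Js\subset J$. Thus $J=V$, which contradicts $\rho(V)=d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{finite.prop}]
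Let $Y$ be the normalization of the closure of the image of $X\to\bar X^V$, $x\mapsto(gx)_{g\in V}$, with projections $\pi_g\colon Y\to\bar X$. The divisors $H_g:=\pi_g^*H$ are effective and nef. The group $V$ acts on $Y$, and $h^*H_g=H_{gh}$. Hence Lemma~\ref{lorentz.lem} applies to $Q:=(\sum t_gH_g)^d$ and $S:=\{g\in V\mid\deg g\leq D\}$. Its constant can be chosen to depend only on $r$ and $d$, as there are only finitely many pairs $(V,S)$ up to isomorphism.

The sheaf $\OOO_Y(H_g)\subset K(X)$ is generated by the functions $f\circ g$, $f\in\OOO_1$. So $(\deg g)H_1-H_g$ is effective. Intersecting with nef divisors we get
$$
(H_{g_1}\cdots H_{g_d})\leq (H^d)\prod_i\deg g_i,\qquad\text{hence}\qquad Q(S^d)\leq (H^d)\,r^dD^{d^2}.
$$
On the other hand, the pole order of $f\circ g$ along a prime divisor of $\bar X$ is at most the coefficient of this divisor in $\pi_{1*}H_g$, which is at most $(H_g\cdot H_1^{d-1})\leq Q(V)$. Since all poles lie in the support of $H$, this gives $\deg g\leq Q(V)\leq C\,Q(S^d)$ for all $g\in V$.
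\end{proof}

\subsection*{Expanding subgroups}
The degree of a closed subset of $\AA^N$ over an algebraically closed field is the sum of the degrees of all its irreducible components. We recall the \name{B\'ezout} inequalities \cite[Theorem~1]{Hei}, \cite[Proposition~2.3]{HS}: one has $\deg(W\cap W')\leq\deg W\deg W'$, and a subset of $W$ cut out by polynomials of degree $\leq m$ has degree $\leq m^{\dim W}\deg W$. It follows that $\deg gW\leq(\deg g)^d\deg W$ for irreducible $W\subset X$ and $g\in\Aut(X)$.

Step (c) below is modelled on the zero estimates of \name{Masser-W\"ustholz} \cite{MW}. Step (e) is a quantitative version of the argument for commuting automorphisms with a dense orbit in \cite[\S3.3]{CRX}.

\begin{proof}[Proof of Theorem~\ref{thm2}]
By Remark~\ref{rank.rem} we may replace $X$ by the normalization of $X_{\bar K}$, and so use the notation of the previous section. For a subgroup $U'\subset U$ and a real number $D\geq 1$ put $U'(D):=\{u\in U'\mid\deg u\leq D\}$.

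\par\smallskip
(a) \emph{If $U'\subset U$ is non-trivial and normal in $\Gamma$, then for every $a$ we have $|U'(D)|>D^a$ for all large $D$.} The degrees of the conjugates of a fixed element grow at most exponentially with the word length. As $U$ is expanding, there is an $\varepsilon>0$ such that, for large $D$, the set $U'(D)$ contains $m\geq D^\varepsilon$ elements which are linearly independent over $\Fp$. Fix $s$. Any $s$ of these elements generate a group of order $p^s$, so their product has degree $\leq C_{p^s}D^{d^2}$ by Proposition~\ref{finite.prop}. Hence $|U'(C_{p^s}D^{d^2})|\geq\binom{m}{s}$. Since $s$ is arbitrary, the claim follows.

\par\smallskip
(b) Let $\Omega$ be an algebraic closure of $K(X)$ and $x\in X(\Omega)$ the generic point. For each generator $\gamma$ of $\Gamma$, extend $f\mapsto f\circ\gamma$ to an automorphism $\sigma_\gamma$ of $\Omega$. It acts coordinatewise on $X(\Omega)$, and this action commutes with $\Aut(X)$. The bijection $\hat\gamma:=\sigma_\gamma^{-1}\circ\gamma$ of $X(\Omega)$ is a homeomorphism, and
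$$
\hat\gamma x=x,\qquad \hat\gamma u\hat\gamma^{-1}=\gamma u\gamma^{-1}\quad\text{for }u\in U.
$$
Fix $c\geq 1$ such that $\deg(\gamma^{-1}u\gamma)\leq c\deg u$ and $\deg\hat\gamma W\leq c\deg W$ for all generators $\gamma$, all $u\in U$ and all irreducible closed $W\subset X_\Omega$.

Call such a set $W$ \emph{stable} if $x\in W$ and $\hat\gamma W=W$ for all generators $\gamma$. Then $U_W:=\{u\in U\mid uW=W\}$ is normal in $\Gamma$. Among the stable sets with non-trivial $U_W$, which include $X_\Omega$, choose one of minimal dimension and call it $Y$. The group $U_Y$ is infinite by (a), and we will show that it is generically algebraic. The main point is that for all large $D$ the following holds.
\begin{enumerate}
\item[(D)] A polynomial over $\Omega$ of degree $\leq D^2$ which vanishes on $U_Y(D)x$ vanishes on $Y$.
\end{enumerate}

(c) Suppose that $f$ violates (D). Put $T:=D^{1/d}$ and $S:=U_Y(T)$, so that $S^d\subset U_Y(D)$. For $0\leq j\leq d$ define
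$$
Y_j:=\{y\in Y\mid f(uy)=0\text{ for all }u\in S^j\}\supset S^{d-j}x.
$$
Then $\deg Y_j\leq D^{3d}\deg Y$. Let $e_j$ be the largest dimension of a component of $Y_j$ which meets $S^{d-j}x$. Since $d>e_0\geq\cdots\geq e_d\geq0$, we have $e_j=e_{j+1}$ for some $j$. Take a component $W_0$ of $Y_{j+1}$ of this dimension which contains a point $vx$, $v\in S^{d-j-1}$. For $u\in S$ the set $uW_0$ lies in $Y_j$, meets $S^{d-j}x$ and has dimension $e_j$, so it is a component of $Y_j$. As $U$ is commutative, $W:=v^{-1}W_0$ is an irreducible closed set with
\begin{equation}\label{small.eq}
x\in W\subsetneq Y,\qquad \deg W\leq b,\qquad |\{uW\mid u\in U_Y(T)\}|\leq b,
\end{equation}
where $b=D^{4d}\deg Y$.

\par\smallskip
(d) If $W$ satisfies \eqref{small.eq} and $\hat\gamma W\neq W$ for a generator $\gamma$, let $W'$ be a component of $W\cap\hat\gamma W$ through $x$. Then $\dim W'<\dim W$, and $W\cap\hat\gamma W$ has degree $\leq cb^2$. Since $u\hat\gamma W=\hat\gamma(\gamma^{-1}u\gamma)W$, there are at most $b^2$ sets $u(W\cap\hat\gamma W)$ with $u\in U_Y(T/c)$, and each has at most $cb^2$ components. Hence $W'$ satisfies \eqref{small.eq} with $(T/c,\,cb^4)$ in place of $(T,b)$.

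For large $D$ we thus reach, after at most $d$ steps, a stable set $W$ which satisfies \eqref{small.eq} with the parameters $(D^{1/d}/c^d,\,D^a)$, where $a$ depends only on $d$. By (a) we have $|U_Y(D^{1/d}/c^d)|>D^a$ for large $D$. So $uW=u'W$ for two different elements $u,u'$, and $U_W$ is non-trivial. This contradicts the choice of $Y$ and proves (D).

\par\smallskip
(e) Let $D$ be large, $f\in\OOO_1$ and $u\in U_Y(D^2)$. By (D), the evaluations at the points of $U_Y(D)x$ span the dual of the space of polynomial functions of degree $\leq D$ on $Y$. So there are $c_v\in\Omega$, $v\in U_Y(D)$, almost all zero, with $h(ux)=\sum c_v\,h(vx)$ for all $h$ of degree $\leq D$. Taking $h=f\circ v'$ with $v'\in U_Y(D)$ and using commutativity, we find that
$$
f\circ u-\sum_v c_v\,f\circ v
$$
vanishes on $U_Y(D)x$. It has degree $\leq D^2$, hence vanishes on $Y$. Therefore the $\Omega$-span of the functions $(f\circ u)|_Y$, $u\in U_Y(D)$, does not grow when $D$ is squared. It follows that the $(f\circ u)|_Y$, $u\in U_Y$, span a finite dimensional space. Taking sums and products, we get the same for every $f\in\OOO(X)$. Thus the matrix $(f(uvx))_{u,v\in U_Y}$ has finite rank. Its entries are the elements $f\circ uv$ of $K(X)$, and we conclude by Remark~\ref{rank.rem}.
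\end{proof}

\subsection*{Additive actions}
We write a $\Ga$-action on an integral affine variety $X$ as a homomorphism $\delta\colon\OOO(X)\to\OOO(X)[t]$. Substituting an invariant $c\in\OOO(X)^\delta$ for $t$ gives an automorphism $\delta_c$ of $\OOO(X)$ which is the identity modulo $c$. If $\delta$ is non-trivial, then $c\mapsto\delta_c$ is a homomorphism with finite kernel.

\begin{prop}\label{additive.prop}
Let $X$ be an integral affine $K$-variety, and let $Z\subset\Aut(X)$ be an infinite elementary abelian $p$-group which is generically algebraic and lies in a finitely generated subgroup. Then $\Char K=p$, and there is a non-trivial $\Ga$-action on $X$ which commutes with $Z$ and fixes all elements of $\OOO(X)^Z$. Moreover, every non-zero $Z$-stable ideal of $\OOO(X)$ contains infinitely many $Z$-invariants.
\end{prop}
\begin{proof}
(a) Put $\OOO:=\OOO(X)$ and $F:=K(X)^Z$. The orbits of a finite set of generators of $\OOO$ span a finite dimensional $F$-vector space $W$, and $Z\subset\GL(W)$. So $F$ is infinite. Also $\Char K=p$, since otherwise $Z$ would be diagonalizable over $\bar F$ and hence finite. Thus $Z$ acts unipotently on the span of each orbit. Applying operators $u-1$ repeatedly, we see that every non-zero $Z$-stable ideal contains a non-zero invariant. For the ideal of denominators of an element of $F$ this gives $F=\Frac\OOO^Z$. In particular $\OOO^Z$ is infinite, and the last assertion follows.

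\par\smallskip
(b) Since $Z$ lies in a finitely generated group, $\OOO=\OOO'\otimes_BK$ for a finitely generated ring $B\subset K$ and a finitely generated $Z$-stable $B$-subalgebra $\OOO'\subset\OOO$. We have $\OOO^Z=\OOO'^Z\otimes_BK$, and $Z$ is generically algebraic on the $\Fp$-variety $\Spec\OOO'$ by Remark~\ref{rank.rem}. A $\Ga$-action on $\OOO'$ which fixes $\OOO'^Z\supset B$ extends to $\OOO$. So we can assume that $K=\Fp$.

\par\smallskip
(c) The closure $\bar Z$ of $Z$ in $\GL(W)$ is a smooth commutative $F$-group killed by $p$. It acts on the $F$-algebra $F\OOO$, which is a quotient of the symmetric algebra of $W$ by a $Z$-stable ideal. Suppose that $\bar Z$ contains a copy of $\Ga$. We get a non-trivial $F$-linear action $F\OOO\to F\OOO[t]$ commuting with $Z$. Since $F=\Frac\OOO^Z$, it maps $\OOO$ into $\OOO[t]$ after $t$ has been multiplied by a suitable non-zero element of $\OOO^Z$, and we are done.

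\par\smallskip
(d) It remains to exclude that $\bar Z$ contains no $\Ga$. In this case a theorem of \name{Tits} \cite[Lemma~B.1.7 and Proposition~B.1.13]{CGP} says that the identity component $\bar Z^0$ is isomorphic to the subgroup of some $\Ga^r$ given by an equation
\begin{equation}\label{wound.eq}
\sum_{i=1}^r a_iy_i^{q_i}=\sum_{i=1}^r\ \sum_{p^j<q_i}a_{ij}y_i^{p^j},
\end{equation}
where the $q_i$ are powers of $p$ and the left hand side has no non-trivial zero in $F^r$.

We claim that the coordinates $y_i(u)$ of all $u\in Z\cap\bar Z^0$ lie in a finitely generated normal ring $C$ with field of fractions $F$. Choose a basis $w_1,\ldots,w_m\in\OOO$ of $W$. By Lemma~\ref{artin.lem} there are $u_i\in Z$ with $a:=\det(u_iw_j)\neq0$, and by \name{Cramer}'s rule the matrix entries of all $u\in Z$ belong to $\OOO[a^{-1}]$. Hence the $y_i(u)$ lie in a finitely generated ring $C'\subset K(X)$. We may assume that $C'$ contains a finitely generated normal ring $C$ with field of fractions $F$. After inverting an element of $C$, the $C$-module $C'$ is free, so faithfully flat, and then $C'\cap F=C$. This proves the claim.

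\par\smallskip
(e) Let $v$ be the valuation of one of the boundary divisors of a normal projective completion of $\Spec C$, and put $q:=\max q_i$. The valuation ring $\OOO_v$ is a finite module over its subring of $q$th powers. Hence every $F^q$-linear map $\psi\colon F\to F$ has $v\circ\psi$ bounded below on $\OOO_v$. Scaling by $q$th powers, we get $v(\psi(f))\geq v(f)-\mathrm{const}$ for all $f\in F$. The $F^q$-linear map $\bigoplus_i F^{q_i}\to F$, $(z_i)\mapsto\sum a_iz_i$, is injective, and we apply this estimate to the components of a left inverse. For a non-zero solution of \eqref{wound.eq} in $F^r$ and $\mu:=\min_i q_iv(y_i)$ we obtain
$$
\mu\geq v\Bigl(\sum_i a_iy_i^{q_i}\Bigr)-c_1\geq\min(0,\mu/p)-c_2,
$$
with constants $c_1,c_2\geq0$ independent of the solution. So $\mu\geq-2c_2$. Thus the elements $y_i(u)\in C$ have bounded poles on a projective variety over $\Fp$, and they form a finite set. This is impossible, because $Z\cap\bar Z^0$ is infinite.
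\end{proof}

\subsection*{Elementary automorphisms}
Put $G:=\Aut(\AA^n_k)$ and $P_i:=k[x_j\mid j\neq i]$. For $f\in P_i$ let $e_i(f)\in G$ be the automorphism of $k[x_1,\ldots,x_n]$ which fixes $P_i$ and sends $x_i$ to $x_i+f$. We set $E_i:=e_i(P_i)$ and $G_0:=\langle E_1,\ldots,E_n\rangle\supset\SL_n(k)$.

\begin{rem}\label{central.rem}
An infinite subgroup of $E_n$ has ring of invariants $P_n$. If $g\in G$ commutes with such a subgroup, then $gP_n=P_n$ and $gx_n\in\lambda x_n+P_n$ with $\lambda\in k^*$, and so $ge_n(f)g^{-1}=e_n(\lambda^{-1}gf)$. In particular, an infinite subgroup of $E_n$ which contains $e_n(1),e_n(x_1),\ldots,e_n(x_{n-1})$ has centralizer $E_n$.
\end{rem}

\begin{lem}\label{action.lem}
Let $G_0$ act on a geometrically integral affine $K$-variety $X$, with $E_n$ acting faithfully, and let $\cc\subset\OOO(X)$ be a non-zero $G_0$-stable ideal. Then $\Char K=p$. Moreover, there are a subgroup $Z\subset E_n$ whose centralizer in $G$ is $E_n$, a non-trivial $\Ga$-action $\delta$ on $X$, and infinitely many $c\in\cc\cap\OOO(X)^\delta$ such that $\delta_c$ commutes with the action of $Z$.
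\end{lem}
\begin{proof}
By $(*)$ there is a $w\in k[x_1,\ldots,x_{n-2}]$ which is transcendental over $\Fp$. Denote the last two coordinates by $y,z$. Let $\Gamma\subset G_0$ be generated by the translation $(y,z)\mapsto(y,z+1)$ and the maps
$$
\omega(y,z):=(z,-y),\qquad \phi_\epsilon(y,z):=(y,z+w^\epsilon y^p)\quad(\epsilon=0,1),
$$
all of which fix the other coordinates. Let $U\subset\Gamma$ consist of those elements which are translations by a vector $(a,b)\in\Fp[w]^2$. The maps $\omega$ and $\phi_\epsilon$ are additive in $(y,z)$. So $U$ is normal, and conjugation acts on the vectors by the same formulas.

We have $\phi_\epsilon\omega(a,b)=(b,-a+w^\epsilon b^p)$. Applying $\omega$ if necessary and then $\phi_1\omega$, we can move any non-zero vector to one with $\deg b>\max(0,\deg a)$, where the degrees are taken in $w$. This condition is preserved by $\phi_\epsilon\omega$, which replaces $\deg b$ by $p\deg b+\epsilon$. Hence the $2^\ell$ products of $\ell$ factors $\phi_0\omega$, $\phi_1\omega$ produce vectors whose second entries have pairwise different degrees. So $U$ is expanding.

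The commutator of $\phi_0$ with $(a,b)$ is $(0,a^p)\in E_n$. Therefore every non-trivial normal subgroup of $\Gamma$ contained in $U$, being infinite and stable under $\omega$, meets $E_n$ in an infinite group. In particular, $U$ acts faithfully on $X$, and Theorem~\ref{thm2} yields an infinite subgroup of $U\cap E_n$ which is generically algebraic on $X$. Let $Z$ be generated by this subgroup and $e_n(1),e_n(x_1),\ldots,e_n(x_{n-1})$. It has centralizer $E_n$ (Remark~\ref{central.rem}) and is generically algebraic (Remark~\ref{rank.rem}). Now take $\delta$ from Proposition~\ref{additive.prop} and $c\in\cc\cap\OOO(X)^Z$.
\end{proof}

\subsection*{Coordinates}
The ideal $\cc$ in the next statement is only needed for reducible varieties. In step (d) of the proof a ring structure is recognized from the multiplications and a power map, which are known to be morphisms only one at a time; compare \name{Andrist-Kraft} \cite[Proposition~2]{AK}.

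\begin{prop}\label{coord.prop}
Let $G$ act faithfully on a geometrically integral affine $K$-variety $X$. Assume that, for some non-zero $G$-stable ideal $\cc\subset\OOO(X)$, every automorphism of $X$ which is the identity modulo $\cc$ belongs to $G$. Then $K\simeq k$, and the normalization of $X$ is isomorphic to $\AA^n_K$. If $k$ is infinite, then $X$ is normal and $\cc=\OOO(X)$.
\end{prop}
\begin{proof}
Put $\OOO:=\OOO(X)$ and $L:=K(X)$. Take $\delta$ from Lemma~\ref{action.lem}, and set $A:=\OOO^\delta$ and $F:=\Frac A$. The ring $A=\OOO\cap F$ is infinite. Like every non-trivial $\Ga$-action, $\delta$ has a local slice \cite[Chap.~I, \S1]{Miy}: there are $s\in\OOO$ and $a\in A\setminus\{0\}$ such that $\OOO[a^{-1}]=A[a^{-1}][s]$ is a polynomial ring and $\delta(s)\in s+A[t]$.

For $c\in F$ let $\tau_c$ be the $F$-automorphism $s\mapsto s+c$ of $L=F(s)$. Put
$$
I:=\{c\in F\mid\tau_c\in G\},\qquad M:=\{\tau_c\mid c\in I\}.
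$$
Choose a non-zero $c_0\in\cc\cap A$. Expanding generators of $\OOO$ in powers of $s$ we see that, for large $m$ and $c\in J:=c_0a^mA$, the map $\tau_c$ preserves $\OOO$ and is the identity modulo $\cc$. So $I$ contains the non-zero ideal $J$ of $A$. The automorphisms $\delta_c$ of Lemma~\ref{action.lem} lie in $M$ and centralize $Z$. Hence $\Delta:=M\cap E_n$ is infinite.

\par\smallskip
(a) \emph{We have $M=E_n$.} An element $g\in E_n$ commutes with $\Delta$, so it preserves $L^\Delta=F$ and $F\OOO=F[s]$. Thus $gs\in\lambda_gs+F$ with $\lambda_g\in F^*$, and $g\tau_cg^{-1}=\tau_{g(c)/\lambda_g}$. In particular $E_n$ normalizes $M$. Likewise, Remark~\ref{central.rem} applies to every $h\in M$, with $\lambda=1$ because $h^p=1$. So $M$ acts on $P_n$, with kernel $\Delta$.

For $h,h'\in M$ and $f\in P_n$, the commutator $e_n(hf-f)$ of $h$ and $e_n(f)$ lies in $M$, hence commutes with $h'$. This means that $h'h-h'-h+1=0$ on $P_n$. By the linear independence of characters, two elements of $M$ which act non-trivially on $P_n$ act in the same way. So $[M:\Delta]\leq2$.

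Given $b\in A$, we can therefore find a non-zero $c\in J$ with $\tau_c,\tau_{bc}\in\Delta$. For $g\in E_n$ this gives $g(c)=\lambda_gc$ and $g(bc)=\lambda_gbc$, whence $g(b)=b$. So $g$ fixes $F$ and $\lambda_g=1$, i.e.\ $g\in M$. Thus $E_n\subset M$, and equality holds because $E_n$ is its own centralizer.

\par\smallskip
(b) The groups $E_i$ are conjugate in $G$. Putting $F_i:=L^{E_i}$, we get $F_i\OOO=F_i[s_i]$, where $E_i$ acts on $s_i$ by translations. Every infinite subgroup of $E_i$ has fixed field $F_i$. Scale $s_i$ so that $e_i(1)s_i=s_i+1$; it is then unique up to adding an element of $F_i$. The formula
$$
e_i(f)s_i=s_i+\theta_i(f)
$$
defines an injective additive map $\theta_i\colon P_i\to F_i$ with $\theta_i(1)=1$. By uniqueness,
\begin{equation}\label{equiv.eq}
\theta_j(gf)=g\,\theta_i(f)\qquad\text{if } g\in G,\ gx_i=x_j\text{ and }gP_i=P_j.
\end{equation}
By (a) we have $\theta_n(P_n)=c_1^{-1}I$ with $c_1=e_n(1)s-s\in A$. Hence $J\subset\theta_n(P_n)$.

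Let $i\neq j$. The ring $P_i\cap P_j$ is infinite by $(*)$. For $f\in P_i\cap P_j$, the element $\theta_i(f)$ is fixed by $e_j(P_i\cap P_j)$ because of \eqref{equiv.eq}. So it is fixed by $E_j$ as well as by $E_i$. The group $\langle E_i,E_j\rangle$ contains the map $x_i\mapsto x_j$, $x_j\mapsto-x_i$, and applying \eqref{equiv.eq} to this map we find $\theta_j(f)=\theta_i(f)$. We can therefore drop the index of $\theta$ and define
$$
\xi_i:=\theta(x_i)\in\bigcap_{j\neq i}F_j .
$$
For $b\in P_i\cap P_j$ we have $e_i(b)\xi_i=\theta_j(x_i+b)=\xi_i+\theta(b)$. So $\xi_i-s_i$ is fixed by an infinite subgroup of $E_i$ and lies in $F_i$. Hence we can take $s_i=\xi_i$.

\par\smallskip
(c) Put $R:=k[x_1,\ldots,x_{n-2}]$, $E':=e_{n-1}(R)$, $F':=F_{n-1}\cap F_n$ and $\eta:=\xi_{n-1}$. The group $E'$ preserves $F=F_n$, and $F^{E'}=F'$, while $L^{E'}=F_{n-1}$. By Lemma~\ref{artin.lem}, applied in $F$ and in $L$, elements of $F$ which are linearly dependent over $F_{n-1}$ are linearly dependent over $F'$. For $f\in F\subset F_{n-1}(\eta)$ this applies to the elements $\eta^i,f\eta^j$ and shows that $f\in F'(\eta)$. Hence
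$$
F=F'(\eta)\qquad\text{and}\qquad A\subset F'(\eta)\cap F_{n-1}[\eta]=F'[\eta].
$$

(d) \emph{The map $\theta\colon R\to F'$ is a ring homomorphism.} Let $f\in R[x_{n-1}]$ be an additive polynomial in $x_{n-1}$, and write $\theta(f)=q(\eta)$ with $q\in F'(t)$. By \eqref{equiv.eq},
$$
q(t+\theta(r))=q(t)+\theta(f(r))\quad\text{for all }r\in R.
$$
Since $\theta(R)$ is infinite, $q$ has no finite poles. The polynomial $q-q(0)$ sends $\theta(r)$ to $\theta(f(r))$. Call it $\mu_b$ if $f=bx_{n-1}$ with $b\in R\setminus\{0\}$, and $\pi$ if $f=x_{n-1}^p$. These polynomials are non-constant, and the identity $(br)^p=b^pr^p$ gives
$$
\pi\circ\mu_b=\underbrace{\mu_b\circ\cdots\circ\mu_b}_{p}\circ\,\pi .
$$
Comparing degrees we get $\deg\mu_b=1$. As $\mu_b(0)=0$ and $\mu_b(1)=\theta(b)$, it follows that $\theta(br)=\theta(b)\theta(r)$. So $k':=\theta(k)$ is a field isomorphic to $k$, and $\theta(R)=k'[\xi_1,\ldots,\xi_{n-2}]$ is a polynomial ring.

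\par\smallskip
(e) \emph{We have $\OOO\subset k'[\xi_1,\ldots,\xi_n]$, with the same field of fractions.} Let $\mathfrak a\supset J$ be the largest ideal of $A$ contained in $\theta(P_n)$. For $c\in F'$, the ideal $\{b\in\mathfrak a\mid bc\in\mathfrak a\}$ is non-zero and $E'$-stable. A non-zero element $b$ of minimal degree in $\eta$ is fixed by $E'$, so $b\in F'$. Now $\theta(P_n)\cap F'=\theta(R)$ by \eqref{equiv.eq}, because $P_n^{E'}=R$. Hence $b,bc\in\theta(R)$, and so $F'=k'(\xi_1,\ldots,\xi_{n-2})$.

Thus $L=k'(\xi_1,\ldots,\xi_n)$, and the $\xi_i$ are algebraically independent over $k'$. Since $F_i$ contains $k'(\xi_j\mid j\neq i)$ and $\xi_i$ is transcendental over $F_i$, these two fields are equal. Therefore $\OOO\subset\bigcap_iF_i[\xi_i]=k'[\xi_1,\ldots,\xi_n]$. Note that $\OOO$ and $\cc$ are stable under all translations $\xi\mapsto\xi+c$, $c\in k'^n$, as these belong to $G$.

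\par\smallskip
(f) \emph{We have $k'=K$.} The non-zero elements of $K$ are units of $k'[\xi]$, so $K\subset k'$. Choose a finitely generated normal $K$-algebra $B$ with field of fractions $k'$ such that $\OOO\subset B[\xi]$, and take $f\in\OOO\setminus k'$. By the stability under translations, all values of $f$ on $k'^n$ lie in $B$. If $k'$ were transcendental over $K$, there would be a non-trivial discrete valuation $v$ of $k'$ with $v\geq0$ on $B$. But on a line where $f$ is non-constant, $v\circ f$ is not bounded below. So $k'$ is algebraic over $K$, and $k'=K$ because $X$ is geometrically integral.

\par\smallskip
(g) The set $\theta(P_n)$ contains polynomials $h\in K[\xi_1]$ of arbitrarily large degree. For $n\geq3$ this follows from (d). For $n=2$ it holds because $J$ is a non-zero ideal of the ring $A\subset K[\xi_1]$, whose field of fractions is $K(\xi_1)$. The functions $\xi_n+h(\xi_1)$ are images of $\xi_n$ under automorphisms of the normalization $\tilde X$, so their pole orders along the prime divisors of $\tilde X$ are uniformly bounded. Hence $\xi_1$ has no pole on $\tilde X$. Permuting the variables we get the same for all $\xi_i$, and so $\OOO(\tilde X)=K[\xi_1,\ldots,\xi_n]$.

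If $K$ is infinite, a non-zero ideal of $K[\xi]$ which is stable under all translations is the unit ideal. We apply this first to the conductor of $\OOO$ in $K[\xi]$, and then to $\cc$.
\end{proof}

\subsection*{Proof of the main result}
We identify $\Aut(X)$ with $G$.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Part (1) is Proposition~\ref{coord.prop} with $\cc=\OOO(X)$.

For part (2), the elements of $G$ which preserve every irreducible component of $X$ form a normal subgroup of finite index. It meets $E_n$ non-trivially, so it contains $G_0$ by Lemma~\ref{normal.lem} below. Let $X_1$ be a component on which $E_n$ acts non-trivially. The same lemma, applied to the kernel of $G_0\to\Aut(X_1)$, shows that $E_n$ acts faithfully on $X_1$. Let $X'$ be the union of the other components, and $\cc\subset\OOO(X_1)$ the ideal of the scheme $X_1\cap X'$. An automorphism of $X_1$ which is the identity modulo $\cc$ extends to $X$ by the identity on $X'$.

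This applies to the automorphisms $\delta_c$ of $X_1$ given by Lemma~\ref{action.lem}. Their extensions centralize $Z$, hence belong to $E_n$. So the kernel of $G_0\to\Aut(X')$ meets $E_n$ non-trivially, and $G_0$ acts trivially on $X'$, again by Lemma~\ref{normal.lem}.

The centralizer of $G_0$ in $G$ lies in $E_1\cap E_n=\{1\}$. If $gX_1\neq X_1$ for some $g\in G$, then $gG_0g^{-1}$ would centralize $G_0$. So $G$ preserves $X_1$ and $\cc$. The kernel of $G\to\Aut(X_1)$ also centralizes $G_0$, and is therefore trivial. Now Proposition~\ref{coord.prop} gives $K\simeq k$, $X_1\simeq\AA^n_K$ and $X_1\cap X'=\emptyset$. As $X$ is connected, $X=X_1$.
\end{proof}

\begin{lem}\label{normal.lem}
Let $k$ be infinite. If a subgroup $N\subset G$ is normalized by $G_0$ and $N\cap E_n\neq\{1\}$, then $G_0\subset N$.
\end{lem}
\begin{proof}
Take $e_n(f)\in N$ with $f\neq0$ of minimal degree. Its commutators with translations correspond to polynomials of smaller degree, so they are trivial and $f$ is constant. Conjugating by $\SL_n(k)$ we see that $N$ contains all translations. Hence $N$ contains $e_n(h)$ for every $h$ in the $k$-span of the differences
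$$
f(x_1+c,x_2,\ldots)-f(x_1,x_2,\ldots),\qquad f\in P_n,\ c\in k.
$$
Since $k$ is infinite, this span contains the coefficients of the positive powers of $t$ in $f(x_1+t,x_2,\ldots)$. Given $h\in P_n$, choose a power $q>\deg h$ of $p$. For $f=x_1^qh$ the coefficient of $t^q$ is $h$. So $E_n\subset N$, and the other $E_i$ are conjugate to $E_n$ under $\SL_n(k)$.
\end{proof}

\end{document}
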